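\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\setlist[enumerate]{label=$(\arabic*)$}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bJ}{\mathbf{J}}
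\newcommand{\bF}{\mathbf{F}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}

\title[Restriction to subvarieties of small codimension]{A restriction theorem for stable sheaves on smooth subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Bogomolov's restriction theorem on projective space from divisors to arbitrary smooth subvarieties of more than half the dimension. A stable sheaf on $\PP^N$ stays stable on every such subvariety which lies on no hypersurface of small degree. More precisely, any failure of stability is inherited from a subvariety of bounded degree. This follows from an extension theorem for rational maps, which we prove by means of a Hodge index inequality weighted by a Chern class of the normal bundle. Examples show that both theorems fail in every dimension below $N/2$.
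\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Mehta and Ramanathan \cite{MR84} proved that a slope stable sheaf on a projective manifold stays stable on a general hypersurface of large degree, and Flenner \cite{Fle84} found an effective bound for semistability. Bogomolov \cite{Bog94} showed that the word ``general'' can be dropped: a stable bundle on a surface is stable on \emph{every} smooth curve in a large multiple of the polarization. Langer \cite{Lan04} obtained an effective form of this theorem in all dimensions. For a stable bundle $\cE$ on $\PP^N$, it reads
\begin{equation}
\label{eq-intro}
X\subset\PP^N\text{ is a smooth hypersurface of large degree}
\quad\Longrightarrow\quad
\cE|_X\text{ is stable}.
\end{equation}

The proof of \eqref{eq-intro} applies the Bogomolov inequality to an elementary modification along $X$. It can be iterated along a flag of divisors, but it does not reach an arbitrary subvariety. The problem of extending \eqref{eq-intro} to higher codimension was taken up by Paoletti \cite{Pao94}, who treated rank two bundles on $\PP^3$ and space curves that satisfy a positivity condition involving their Seshadri constant. To our knowledge, no restriction theorem was known for all smooth subvarieties of a given codimension greater than one.

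We solve this problem for subvarieties of dimension different from $N/2$. For a coherent sheaf $\cE$ on $\PP^N$ and a subvariety $Y$, let $\cE_Y$ be the pull-back of $\cE$ to the normalization of $Y$, divided by its torsion. If $\cE$ is locally free and $Y$ is smooth, this is just $\cE|_Y$.

\begin{thm}[{= Corollary \ref{cor-restriction}}]
\label{thm-main}
Let $\cE$ be a stable torsion-free sheaf on $\PP^N$. There is an integer $s$ with the following property. If $X\subset\PP^N$ is a smooth subvariety with $2\dim X>N$ which lies on no hypersurface of degree at most $s$, then $\cE_X$ is stable.
\end{thm}

The subvariety $X$ need not be general in its Hilbert scheme, and no upper bound on the degrees of its equations is assumed. For reflexive sheaves, $s$ depends only on $N$, the rank and the first two Chern classes.

It is not enough to assume that $\deg X$ is large. For instance, $T_{\PP^N}$ is unstable on every subvariety of a hyperplane. In this example the instability comes from a larger variety of small degree, and our second result says that this is always the case.

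\begin{thm}[{= Theorem \ref{thm-inherit}}]
\label{thm-main-inherit}
Let $\cE$ be a coherent sheaf on $\PP^N$. There is an integer $D$ with the following property. If $X\subset\PP^N$ is a smooth subvariety with $2\dim X>N$ and $\cE_X$ is not stable, then $X$ is contained in a subvariety $Y$ of degree at most $D$ such that $\cE_Y$ is not stable.
\end{thm}

Both theorems come from a statement about rational maps. For an $m$-dimensional subvariety $Y\subset\PP^N$ and a rational map $\varphi\colon Y\dashrightarrow\PP^M$, we define the \emph{slope} of $\varphi$ by
\[
\mu(\varphi)\coloneqq\frac{\varphi^*\cO(1)\cdot H^{m-1}}{\deg Y}.
\]
Here $H$ is the hyperplane class, and the intersection number is computed on any resolution of $\varphi$. When $Y=\PP^N$, the slope is the degree of the coprime forms that define $\varphi$.

\begin{thm}[{= Theorem \ref{thm-extension}}]
\label{thm-main-extension}
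For all $N,M\in\N$ and $a,\varepsilon>0$, there is an integer $D$ with the following property. Let $X\subset\PP^N$ be a smooth subvariety with $2\dim X>N$, and let $\varphi\colon X\dashrightarrow\PP^M$ satisfy $\mu(\varphi)\le a$. Then $\varphi$ extends to a rational map $\Phi\colon Y\dashrightarrow\PP^M$ on a subvariety $Y\supset X$ such that
\[
\deg Y\le D\quad\text{and}\quad|\mu(\Phi)-\mu(\varphi)|<\varepsilon.
\]
\end{thm}

In particular, if $X$ lies on no hypersurface of degree at most $D$, then $\varphi$ is given by forms of degree less than $\mu(\varphi)+\varepsilon$. For divisors, extension theorems of this kind are due to Sommese \cite{Som76}, Serrano \cite{Ser87} and Paoletti \cite{Pao95}. Fibrations on ample subvarieties of higher codimension are studied in \cite{dFL19}.

The assumption on the dimension is needed.

\begin{thm}[{= Example \ref{ex-counter}}]
\label{thm-main-counter}
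Let $n\ge1$ and $N>2n$. For every $s$, there is a smooth $n$-dimensional subvariety $X\subset\PP^N$, lying on no hypersurface of degree at most $s$, such that $T_{\PP^N}|_X$ is not semistable.
\end{thm}

We do not settle the remaining case $2\dim X=N$, and our constants are not effective; see Subsection \ref{subsec-outlook}.

Let us describe the proof of Theorem \ref{thm-main-extension}. Given a sequence of pairs $(X,\varphi)$, the equations of bounded degree which vanish on almost all $X$ define a limit variety $Y$. The graphs of $\varphi$ define a variety $Y'$ in the same way, and $Y'$ is generically finite over $Y$. We must show that $Y'\to Y$ is birational, and that the curve sections of $X$ are asymptotically proportional to those of $Y$ on every birational model. The difficulty is that $Y$ may be very singular, so that no theorem of Barth type applies to it.

Let $j$ be the codimension of $X$ in $Y$. We consider intersection numbers on the join of $X$ and $Y'$, weighted by the Chern class $c_j$ of the normal bundle of $X$. They are ordinary intersection numbers on a projective bundle, so they satisfy the Hodge index inequality. The smoothness of $X$ implies that, for this weight, the diagonal does not meet the rest of $X\times_{\PP^N}Y'$ in the limit. The Hodge index inequality then forces the rest to have weighted degree zero, and both assertions follow.

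Several ingredients are borrowed. The division into cases according to the equations of small degree goes back to Ellingsrud and Peskine \cite{EP89}. We control these equations by the converse of B\'ezout's inequality due to Chardin and Philippon \cite{CP99} and Walsh \cite{Wal20}. The use of ultrapowers for uniform bounds follows \cite{DS84}; see \cite{ESS21} for an application to small codimension. The argument on the join is a numerical form of the Fulton--Hansen theorem \cite{FH79}. It combines Deligne's construction (see \cite{FL81}) with the proof of connectedness by the Hodge index theorem in \cite{Ram72}. Hodge index inequalities weighted by Chern classes are studied in \cite{RT23}.

Section \ref{sec-prelim} contains the estimates for a single subvariety and the form of the Hodge index theorem that we need. In Section \ref{sec-limit}, we construct the limit varieties. In Section \ref{sec-join}, we study the weighted intersection numbers on the join. Theorems \ref{thm-main}--\ref{thm-main-extension} are proved in Section \ref{sec-proof}, and Theorem \ref{thm-main-counter} in Section \ref{sec-examples}.

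\medskip
\noindent{\bfseries Use of AI.}
This paper, including its proofs, was written by an AI system. It has not been checked by a human.

\medskip
\noindent{\bfseries Notation and conventions.}
The ground field is $\C$, except for the objects in boldface from Section \ref{sec-limit} on. Varieties are reduced and irreducible. Stability means slope stability with respect to $H$, and sheaves of rank at most one count as stable. For a vector bundle $\cG$, we denote by $\PP(\cG)$ the bundle of lines in $\cG$. Thus $c_1(\cO(1))^{\rk\cG-1+l}$ pushes forward to the term of degree $l$ in $c(\cG)^{-1}$. We write $\PP^N=\PP(V)$. Pull-backs of bundles and divisor classes are often denoted by the same letter, and a divisor class is called effective if it contains an effective divisor.

\section{Chern numbers and the Hodge index theorem}
\label{sec-prelim}

\subsection{Equations of small degree}

The following theorem refines a result of \cite{CP99}.

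\begin{thm}[{\cite[Theorem 1.3]{Wal20}}]
\label{thm-walsh}
There is an integer $C_0=C_0(N)$ such that every subvariety $G\subset\C^N$ of codimension $c$ is an irreducible component of $\{g_1=\dots=g_c=0\}$ for some polynomials with $\prod_p\deg g_p\le C_0\deg G$.
\end{thm}

We need equations which are also generically transverse.

\begin{lem}
\label{lem-equations}
There is a constant $C_1=C_1(N)$ such that, for every subvariety $G\subset\C^N$ of codimension $c$, there are polynomials $f_1,\dots,f_c$ which vanish on $G$, have independent differentials at a general point of $G$, and satisfy $\prod_p\deg f_p\le C_1\deg G$.
\end{lem}

\begin{proof}
Take $g_1,\dots,g_c$ as in Theorem \ref{thm-walsh}, in order of increasing degree. Let $(\cO,\mathfrak m)$ be the local ring of $\C^N$ at the generic point of $G$. By B\'ezout's theorem \cite[Theorem 12.3]{Ful98}, the length of $\cO/(g_1,\dots,g_c)$ is at most $C_0$. Hence $\mathfrak m^{C_0}\subset(g_1,\dots,g_c)$.

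Suppose that we have found polynomials $f_1,\dots,f_p$, with $p<c$, which form part of a regular system of parameters of $\cO$. The ring $\cO'\coloneqq\cO/(f_1,\dots,f_p)$ is regular of dimension $c-p$. If $g_1,\dots,g_{p+1}$ all belonged to $\mathfrak m^{C_0+1}\cO'$, then Nakayama's lemma would give $\mathfrak m^{C_0}\cO'\subset(g_{p+2},\dots,g_c)\cO'$, contrary to Krull's height theorem. So one of them, say $g$, has order $t\le C_0$ in $\cO'$.

The Jacobian determinants
\[
h\longmapsto\det\frac{\partial(f_1,\dots,f_p,h)}{\partial(x_{q_0},\dots,x_{q_p})}
\]
generate the module of $\C$-derivations of $\cO'$. In characteristic zero, the order of any nonzero element of $\mathfrak m\cO'$ is lowered by exactly one under one of these derivations. Applying this $t-1$ times to $g$, we get a polynomial $f_{p+1}$ of order one in $\cO'$ with
\[
\deg f_{p+1}\le\deg g_{p+1}+C_0(\deg f_1+\dots+\deg f_p).
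\]
By induction, the ratios $\deg f_p/\deg g_p$ are bounded in terms of $N$.
\end{proof}

\subsection{Chern numbers of the normal bundle}

In this subsection, $X\subset\PP^N$ is a smooth subvariety of dimension $n$, degree $d$ and codimension $c$, where $1\le c\le n$. Its normal bundle $\cN$ is generated by the vector fields coming from $\End(V)$. The self-intersection formula gives
\begin{equation}
\label{eq-self}
c_c(\cN)=dH^c.
\end{equation}
We use the following standard facts on a projective variety; see \cite[Chapter 12 and Appendix B.9]{Ful98}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} A product of Schur classes of globally generated bundles has nonnegative degree on every effective cycle. For any bundle, $c_1^l-c_l$ is a sum of Schur classes.
\item\label{P2} Suppose that a bundle, of rank equal to the dimension, is generated by a space of sections. Then a general section in this space has reduced zeros, and they avoid any given proper closed subset.
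\item\label{P3} For such a bundle, the number of isolated zeros of an arbitrary section is at most the top Chern number.
\end{enumerate}

\begin{lem}
\label{lem-chern}
Let $f_1,\dots,f_c$ be forms of degrees $d_1,\dots,d_c$ which vanish on $X$ and have independent differentials at a general point of $X$. Then
\[
c_l(\cN)\cdot H^{n-l}\le d\,\sigma_l(d_1,\dots,d_c)\qquad(0\le l\le c),
\]
where $\sigma_l$ is the $l$-th elementary symmetric polynomial.
\end{lem}

\begin{proof}
On $X\times\PP^{c-l}$, the differentials $df_p$ define a map
\[
(\cN\boxtimes\cO(1))\oplus\cO_X(1)^{\oplus(n-l)}
\longrightarrow
\bigoplus_{p=1}^c(\cO_X(d_p)\boxtimes\cO(1))\oplus\cO_X(1)^{\oplus(n-l)}
\]
which is generically an isomorphism. The two sides of the inequality are the top Chern numbers of these bundles. By \ref{P2}, the zeros of a general section of the first bundle are isolated zeros of its image. Now apply \ref{P3}.
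\end{proof}

A similar count shows that a rational function with few poles satisfies an equation whose degree does not depend on $d$. Let $x_1,\dots,x_N$ be the coordinates of an affine chart which meets $X$.

\begin{lem}
\label{lem-algebraic}
Let $u$ be a rational function on $X$ whose polar divisor has degree at most $ad$. Then there is a polynomial $f(x,y)$ of degree at most $2^cC_1(N+1)\cdot(a+1)^2$ such that $f(x,u)=0$ and $\partial_yf(x,u)\ne0$ in $\C(X)$.
\end{lem}

\begin{proof}
Let $G\subset\C^{N+1}$ be the closure of the graph of $u$. A general affine subspace of codimension $n$ is given by $n-1$ equations in $x$ and one equation $y=\ell(x)$. On a general curve section of $X$, the function $u-\ell$ has at most $(a+1)d$ poles. Hence $\deg G\le(a+1)d$.

Let $f_0,\dots,f_c$ be equations of $G$ as in Lemma \ref{lem-equations}, of degrees $d_0\le\dots\le d_c$. The vector field $\partial_y$ is not tangent to $G$, so there is a smallest index $q$ such that $\partial_yf_q$ does not vanish identically on $G$. Let $\xi$ be a general vector field on $\PP^N$. Its coefficients in the affine chart have degree at most two, and we let it act on $\C[x,y]$ with $\xi y=0$. Set
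\[
g_p\coloneqq\xi f_p\quad(p<q),\qquad
g_p\coloneqq\partial_yf_q\cdot\xi f_p-\partial_yf_p\cdot\xi f_q\quad(p>q).
\]
Then $\deg g_p\le2d_p$.

Consider the dense open subset of $G$ on which the projection to $X$ is an open embedding, the $df_p$ are independent, and $\partial_yf_q\neq0$. At a point of this set, $\xi$ is tangent to $X$ if and only if $\xi+\lambda\partial_y$ is tangent to $G$ for some $\lambda\in\C$. This means that all $g_p$ vanish. By \eqref{eq-self} and \ref{P2}, the $g_p$ and $n-c$ general affine functions of $x$ therefore have at least $d^2$ isolated common zeros on $G$. By \ref{P3},
\[
d^2\le\deg G\prod_{p\ne q}2d_p\le\frac{2^cC_1(N+1)\cdot(\deg G)^2}{d_q}.
\]
Thus $f=f_q$ has the required properties.
\end{proof}

\subsection{The Hodge index theorem for a reducible divisor}

\begin{lem}
\label{lem-hodge}
Let $W$ be a normal projective variety, and let $\Omega$ be a product of $\dim W-2$ nef Cartier classes. Let $F$ be an effective Cartier divisor, written as a sum $F=F_1+F_2$ of Weil divisors, where $F_1$ is prime and is not a component of $F_2$. Let $B$ be an effective Cartier divisor on $F_1$. Assume that near each point of $F_1$ there is a regular function $h$ on $W$ such that $h|_{F_1}$ is an equation of $B$ and $\dv(h)\ge F_2$.

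Then, for any Cartier class $\zeta$, there is a number $\epsilon$ with $0\le\epsilon\le\Omega\cdot B$ such that the matrix
\[
\begin{pmatrix}
\Omega FF_1-\epsilon&\epsilon&\Omega\zeta F_1\\
\epsilon&\Omega FF_2-\epsilon&\Omega\zeta F_2\\
\Omega\zeta F_1&\Omega\zeta F_2&\Omega\zeta^2
\end{pmatrix}
\]
has at most one positive eigenvalue.
\end{lem}

\begin{proof}
The conclusion is preserved under scaling and limits, so we may assume that the factors of $\Omega$ are very ample. General members cut out a normal surface $S$. Set $C_p\coloneqq F_p|_S$, and let $\epsilon\coloneqq C_1\cdot C_2$ be Mumford's intersection number (\cite{Mum61}, \cite[Example 7.1.16]{Ful98}). Our matrix is the intersection matrix of $C_1$, $C_2$ and $\zeta|_S$. It has at most one positive eigenvalue by the Hodge index theorem on a resolution of $S$.

For effective curves without common components, Mumford's number is a sum of local terms. These are nonnegative and bilinear, and they are the usual local intersection numbers if one of the curves is Cartier. Thus, at each point $x\in C_1$,
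\[
0\le(C_1\cdot C_2)_x\le(C_1\cdot\dv(h|_S))_x=\operatorname{ord}_x(B|_{C_1}).
\]
Summing over $x$ gives $0\le\epsilon\le\Omega\cdot B$.
\end{proof}

When $\epsilon$ vanishes, the next lemma will show that one of the two parts of $F$ is numerically negligible.

\begin{lem}
\label{lem-numerical}
Let $(\alpha_b)_{b\ge0}$ and $(\beta_b)_{b\ge0}$ be sequences of nonnegative numbers which vanish for $b>N$, and set $\eta_b\coloneqq\sum_{t\ge b}(\alpha_t+\beta_t)$. Assume that, for $0\le b\le N$, the matrix
\[
\begin{pmatrix}
\alpha_b-\alpha_{b+1}&0&\alpha_{b+1}\\
0&\beta_b-\beta_{b+1}&\beta_{b+1}\\
\alpha_{b+1}&\beta_{b+1}&\eta_{b+2}
\end{pmatrix}
\]
has at most one positive eigenvalue. Then one of the two sequences is zero.
\end{lem}

\begin{proof}
Otherwise, let $p$ and $q$ be the largest indices with $\alpha_p>0$ and $\beta_q>0$. By symmetry, we may assume that $p\le q$. For the matrix with $b=p$, the vectors $(1,0,0)$ and $(0,1,1)$ are orthogonal. Their squares are $\alpha_p>0$ and $\beta_p+\beta_{p+1}+\eta_{p+2}\ge\beta_q>0$. This is a contradiction.
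\end{proof}

\section{Limits of smooth subvarieties}
\label{sec-limit}

\subsection{The limit variety}

Fix a nonprincipal ultrafilter on $\N$. The words ``almost all $i$'', as well as $\lim$, $O(\cdot)$ and $o(\cdot)$, refer to this ultrafilter. Let $K$ be the corresponding ultrapower of $\C$. It is an algebraically closed field, and a polynomial over $K$ is represented by a sequence of complex polynomials of bounded degree.

Any finite collection of varieties, morphisms and coherent sheaves over $K$ is defined over a finitely generated $\C$-subalgebra of $K$. Representatives of the generators give, for almost all $i$, a closed point of the spectrum of this algebra. Every dense open subset contains almost all of these points. Taking fibers, we obtain from an object $\bZ$ over $K$ a complex object $Z_i$ for almost all $i$. By generic flatness and constructibility, the following pass from the objects over $K$ to almost all fibers: irreducibility, smoothness, birationality, global generation, ranks, inclusions of ideals, and intersection numbers.

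\begin{setup}
\label{setup}
\leavevmode
\begin{itemize}
\item Let $X_i\subset\PP^N$ $(i\in\N)$ be smooth subvarieties of dimension $n$ and codimension $c$, where $1\le c<n$.
\item Let $\varphi_i\colon X_i\dashrightarrow\PP^M$ be rational maps whose slopes are bounded.
\item Let $\bY\subset\PP^N_K$ be defined by all forms over $K$ whose representatives vanish on $X_i$ for almost all $i$. Define $\bY'\subset\PP^N_K\times\PP^M_K$ in the same way, using the closed graphs of the $\varphi_i$.
\item Set $m\coloneqq\dim\bY$, $j\coloneqq m-n$ and $k\coloneqq N-m$, so that $c=j+k$.
\end{itemize}
\end{setup}

We usually omit the index $i$. Thus $X$, $\varphi$, $d\coloneqq\deg X$ and the normal bundle $\cN$ depend on $i$, the letter $Y$ stands for the fiber $Y_i$ of $\bY$, and so on. Statements about these objects are meant for almost all $i$.

The ideals in Setup \ref{setup} are prime, because the $X_i$ are irreducible. So $\bY$ and $\bY'$ are varieties, and $\bY$ is the image of $\bY'$. The variety $Y$ contains $X$, and $Y'$ contains the graph of $\varphi$. By construction, no proper closed subset of $\bY$ or $\bY'$ has this property.

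\begin{lem}
\label{lem-limit}
Assume Setup \ref{setup}.
\begin{enumerate}
\item The number $c_l(\cN)\cdot H^{n-l}$ is $O(d^2)$ for every $l$, and it is $o(d^2)$ for $l<j$.
\item The morphism $\bY'\to\bY$ is generically finite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Homogenizing the polynomials of Lemma \ref{lem-equations}, we obtain equations $f_1,\dots,f_c$ of $X$ of degrees $d_1\le\dots\le d_c$, with $\prod_pd_p\le C_1d$. The first assertion follows from Lemma \ref{lem-chern}.

Let $j\ge1$. If $d_{k+1}$ were bounded, then $f_1,\dots,f_{k+1}$ would define forms over $K$ which vanish on $\bY$, and some maximal minor of their Jacobian matrix would not vanish on $\bY$. This is impossible, since $\bY$ has codimension $k$. Hence $\lim d_{k+1}=\infty$. For $l<j$, each monomial of $\sigma_l$ omits one of the $j$ numbers $d_{k+1},\dots,d_c$. Therefore $\sigma_l(d_1,\dots,d_c)\le2^cC_1d/d_{k+1}=o(d)$.

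(2) Choose standard affine charts of $\PP^N$ and $\PP^M$ whose product meets $\bY'$. Let $y$ be a coordinate of the second chart. The function $u=y\circ\varphi$ has a polar divisor of degree at most $\mu(\varphi)d$. The polynomials of Lemma \ref{lem-algebraic} have bounded degree, so they define a polynomial $\mathbf f(x,y)$ over $K$. It vanishes on $\bY'$, while $\partial_y\mathbf f$ does not. Thus $y$ is algebraic over $K(\bY)$.
\end{proof}

\begin{defn}
A \emph{model} is a smooth projective variety $\bZ$ over $K$, with a birational morphism to $\bY'$, such that the induced morphism $\nu\colon\bZ\to\PP^N_K$ has the following properties.
\begin{enumerate}
\item The locus where $d\nu$ is not injective is the support of a reduced divisor $\bR$, possibly zero.
\item The affine cones over the embedded tangent spaces, which are defined on $\bZ\setminus\bR$, extend to a subbundle $\cT\subset V\otimes\cO_{\bZ}$ of rank $m+1$.
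\end{enumerate}
We set $\cQ\coloneqq(V\otimes\cO_{\bZ}/\cT)\otimes\cO(H)$. This is a globally generated bundle of rank $k$.
\end{defn}

Every resolution of $\bY'$ is dominated by a model. Indeed, we first resolve the Gauss map, and then principalize the ideal of the critical locus by blow-ups with centers over that locus.

Fix a model. The graph of $\varphi$ meets the open set over which $Z\to Y'$ is an isomorphism. So there is a rational map $\psi\colon X\dashrightarrow Z$ such that $\nu\circ\psi$ is the inclusion of $X$. Let $\widetilde X\to X$ be a smooth projective birational model on which $\psi$ is a morphism. We are free to replace it by a higher one. The minimality of $\bY'$ gives
\begin{equation}
\label{eq-generic}
\psi(\widetilde X)\not\subset\Sigma\quad\text{for every proper closed subset }\boldsymbol\Sigma\subset\bZ.
\end{equation}
By Lemma \ref{lem-limit} (2), the class $H$ is big on $\bZ$. Hence, for any divisor class $A$ on $\bZ$, there is an integer $t$ such that $tH\pm A$ are effective. By \eqref{eq-generic}, so are $tH\pm\psi^*A$. In particular, the limit
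\[
\gamma(A)\coloneqq\lim\frac{\psi^*A\cdot H^{n-1}}{d}
\]
is finite. The function $\gamma$ is linear, nonnegative on effective divisors, and unchanged by pull-back to a higher model. Also $\gamma(H)=1$.

\subsection{The critical divisor}

We call a globally generated bundle $\cG$ on $\widetilde X$, of rank at most $N+1$, \emph{moderate} if $tH-c_1(\cG)$ is effective for some $t$ independent of $i$. Likewise, an effective divisor $\Pi$ is \emph{moderate} if $tH-\Pi$ is effective for such a $t$. For instance, $\psi^*\cQ$ and $\psi^*R$ are moderate.

\begin{lem}
\label{lem-moderate}
Let $l<j$. Let $\Theta$ be a class of degree $n-l$ on $\widetilde X$ which is a product of Chern classes of moderate bundles and of at most one moderate effective divisor. Then $c_l(\cN)\cdot\Theta=o(d^2)$.
\end{lem}

\begin{proof}
The number is nonnegative by \ref{P1}. We first replace the divisor by $tH$, then each $c_p(\cG)$ by $c_1(\cG)^p$, and finally the factors $c_1(\cG)$ by $tH$, one at a time. By \ref{P1}, none of these steps decreases the number. We conclude by Lemma \ref{lem-limit} (1).
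\end{proof}

Suppose that, on some variety mapping to $X$, the bundle $\cN$ has a locally free quotient $\cG$ of rank $r$. The kernel has rank $c-r$ and total Chern class $c(\cN)c(\cG)^{-1}$. So \eqref{eq-self} gives
\begin{equation}
\label{eq-quotient}
dH^c=c_{c-r}(\cN)\,c_r(\cG)+\sum_{l<c-r}c_l(\cN)\,U_l(\cG),
\end{equation}
where the $U_l$ are universal polynomials in the Chern classes of $\cG$. We apply this identity twice. From now on, we use the weight
\[
w\coloneqq c_j(\cN)\cdot H^{n-c-1},
\]
which is defined because $n>c$.

\begin{prop}
\label{prop-gamma}
Assume Setup \ref{setup}. For every divisor class $A$ on a model,
\[
\gamma(A)=\lim\frac{w\cdot\psi^*(c_k(\cQ)\cdot A)}{d^2}.
\]
\end{prop}

\begin{proof}
We may assume that $A$ is very ample. At a general point of $\widetilde X$, the cone over the tangent space of $X$ lies in $\psi^*\cT$. Both are subbundles of $V\otimes\cO$, so this holds everywhere, and $\psi^*\cQ$ is a quotient of $\cN$. Multiply \eqref{eq-quotient} by $d^{-2}H^{n-c-1}\psi^*A$ and use Lemma \ref{lem-moderate}.
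\end{proof}

\begin{prop}
\label{prop-critical}
Assume Setup \ref{setup}. On every model, we have $\gamma(\bR)=0$.
\end{prop}

\begin{proof}
Let $\mathcal P^1$ be the bundle of first order principal parts of $\cO(H)$ on $\bZ$, and let $\theta\colon V^\vee\otimes\cO\to\mathcal P^1$ be the evaluation map. It has rank at most $m$ along $\bR$. Fix a line bundle $A$ on $\bZ$ such that $(\mathcal P^1)^\vee\otimes A$ is globally generated.

The map $\psi$ is defined at the generic point of every prime divisor $\Gamma\subset X$. For $1\le\rho\le m$, let $\mathcal D_\rho$ be the finite set of those $\Gamma$ at whose generic point $\psi^*\theta$ has rank $\rho$. Let $\Pi_\rho$ be the part of $\psi^*R$ supported on the strict transforms $\widetilde\Gamma$ of the members of $\mathcal D_\rho$. It is moderate. Divisors which are exceptional over $X$ have degree zero with respect to $H$, so
\[
\psi^*R\cdot H^{n-1}=\sum_\rho\Pi_\rho\cdot H^{n-1}.
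\]

Fix $\rho$ such that $\mathcal D_\rho$ is nonempty. Composing $\theta$ with a general map $\mathcal P^1\to A^{\oplus\rho}$ on $Z$, we get
\[
V^\vee\otimes\cO_{\widetilde X}\longrightarrow\psi^*A^{\oplus\rho}.
\]
At the generic point of each $\widetilde\Gamma$ with $\Gamma\in\mathcal D_\rho$, this map is surjective and has the same kernel as $\psi^*\theta$ on the fiber. After blowing up $\widetilde X$ away from these points, its image $\mathcal I$ is locally free of rank $\rho$, and $\rho\,\psi^*A-c_1(\mathcal I)$ is effective. Let $\cS\subset V^\vee\otimes\cO$ be its kernel. Then $\cG\coloneqq\cS^\vee\otimes\cO(H)$ is moderate, of rank $N+1-\rho\ge k+1$.

Let $\Gamma\in\mathcal D_\rho$, and let $x\in\Gamma$ be general. A linear form in $\cS_x$ vanishes to order two on $Z$ at $\psi(x)$. Since $\psi$ is a morphism near $x$, the form also vanishes to order two on $X$ at $x$. Thus $\cS\subset\cN^\vee(H)$ at a general point of $\widetilde\Gamma$. Both are subbundles of $V^\vee\otimes\cO$, so the inclusion holds on all of $\widetilde\Gamma$. Hence $\cG|_{\widetilde\Gamma}$ is a quotient of $\cN|_{\widetilde\Gamma}$, and \eqref{eq-quotient} holds on $\widetilde\Gamma$. Only classes $c_l(\cN)$ with $l\le c-k-1<j$ occur in it.

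We multiply by $H^{n-c-1}$ and sum over $\Gamma$ with the multiplicities of $\Pi_\rho$. Lemma \ref{lem-moderate} gives $d\,\Pi_\rho\cdot H^{n-1}=o(d^2)$, which proves the assertion.
\end{proof}

\section{Weighted intersection numbers on the join}
\label{sec-join}

Throughout this section, we assume Setup \ref{setup} and fix a model $\bZ$. Set
\[
\delta\coloneqq\lim\frac{c_j(\cN)\cdot H^{n-j}}{d^2},
\]
which is finite by Lemma \ref{lem-limit}. Our aim is the following theorem.

\begin{thm}
\label{thm-proportional}
The morphism $\bY'\to\bY$ is birational, and $\delta=1/\deg\bY$. For every divisor class $A$ on $\bZ$,
\[
\gamma(A)=\frac{A\cdot H^{m-1}}{\deg\bY}.
\]
\end{thm}

\subsection{Construction of the join}

We use the subscripts $1$ and $2$ for pull-backs of classes from the two factors of $\bZ\times\bZ$. Let
\[
\bJ_0\coloneqq\PP\bigl(\cO(-H_1)\oplus\cO(-H_2)\bigr)\longrightarrow\bZ\times\bZ,
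\]
and let $L$ be the class of $\cO(1)$. A point of $\bJ_0$ over $(z_1,z_2)$ is a line spanned by a pair $(v_1,v_2)\in V\oplus V$, where $v_p$ lies on the line $\nu(z_p)$. In particular, $L$ is nef.

The difference $v_1-v_2$ is a section of $V\otimes\cO(L)$. Its zero scheme is isomorphic to $\bZ\times_{\PP^N}\bZ$ and contains the diagonal $\boldsymbol\Delta\cong\bZ$. Let $\bJ\subset\bJ_0\times\PP^N_K$ be the closed graph of the rational map $[v_1-v_2]$, that is, the blow-up of this zero scheme. Let $\bF$ be the exceptional Cartier divisor, and let $\zeta$ be the hyperplane class of the factor $\PP^N_K$. Then
\begin{equation}
\label{eq-L}
L=\zeta+\bF\qquad\text{and}\qquad\zeta^{N+1}=0.
\end{equation}

We regard $\bJ_0$ and $\bJ$ as schemes over $\bZ$ by the first projection. Near a point of $\boldsymbol\Delta$, our section has the form $\hat\nu(z_1)-\lambda\hat\nu(z_2)$, where $\hat\nu$ is a local lift of $\nu$ to $V$. Over a point $z\notin\bR$, its derivative in $(z_2,\lambda)$ is injective with image $\cT_z$. So, near this point, the zero scheme is the section $\boldsymbol\Delta$ of the smooth morphism $\bJ_0\to\bZ$. It follows that $\bF$ contains
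\[
\mathbf T\coloneqq\PP(\cT)\subset\boldsymbol\Delta\times\PP^N_K.
\]
Moreover, near the part of $\mathbf T$ over $\bZ\setminus\bR$, the morphism $\bJ\to\bZ$ is smooth and $\bF=\mathbf T$ as schemes.

Let $\mathfrak b\coloneqq(\cO(-\bF):\mathcal I_{\mathbf T})$ be the residual ideal. Its zero locus meets $\mathbf T$ only over $\bR$. Hence there is an integer $t_0$ such that
\begin{equation}
\label{eq-residual}
\mathfrak b\cdot\mathcal I_{\mathbf T}\subset\cO(-\bF)
\qquad\text{and}\qquad
\cO_{\mathbf T}(-t_0\bR)\subset\mathfrak b\cdot\cO_{\mathbf T}.
\end{equation}
These inclusions hold on almost all fibers, with the same $t_0$.

\subsection{Realization of the weight by a projective bundle}

Let $\mathcal M$ be the kernel of $\End(V)\otimes\cO_{\widetilde X}\to\cN$, and let $P\coloneqq\PP(\mathcal M)$. The class $\tau$ of $\cO_P(1)$ is nef. Since $c(\mathcal M)^{-1}=c(\cN)$, the product of nef classes
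\[
\Omega_0\coloneqq\tau^{\rk\mathcal M-1+j}\cdot H^{n-c-1}
\]
on $P$ pushes forward to the weight $w$ on $\widetilde X$.

The variety $P\times_ZJ_0$ is a $\PP^1$-bundle over $P\times Z$. Let $W$ be the normalization of the closure, in $P\times_ZJ$, of its open subset $\{v_1\ne v_2\}$. We have
\[
\dim W-\deg\Omega_0=(n+m+1)-j-(n-c-1)=N+2.
\]
The scheme $P\times_ZT$ is a projective bundle over $P$, so it is irreducible. By \eqref{eq-generic} and the local description above, it is a divisor in the closure, and the closure is smooth at its generic point. Therefore exactly one prime divisor $F_1\subset W$ maps into $T$. It is birational to $P\times_ZT$, and it has coefficient one in the pull-back $F$ of the exceptional divisor. Write
\[
F=F_1+F_2\quad\text{on }W.
\]

For a cycle class $\Theta$ of codimension $N+2$ on $W$, we define the \emph{weighted intersection number}
\[
\langle\Theta\rangle\coloneqq\lim\frac{\Omega_0\cdot\Theta}{d^2}.
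\]
Set $\Xi\coloneqq\sum_{b=0}^NL^{N-b}\zeta^b$. By \eqref{eq-L},
\begin{equation}
\label{eq-telescope}
L^{N+1}=\Xi\cdot F_1+\Xi\cdot F_2.
\end{equation}

\begin{lem}
\label{lem-formulas}
For every divisor class $A$ on $\bZ$, we have
\[
\langle L^{N+2}\rangle=\delta\,H^m,\qquad
\langle A_2L^{N+1}\rangle=\delta\,A\cdot H^{m-1},\qquad
\langle A_1\Xi F_1\rangle=\langle A_2\Xi F_1\rangle=\gamma(A).
\]
Here $H^m$ and $A\cdot H^{m-1}$ are computed on $\bZ$.
\end{lem}

\begin{proof}
The push-forward of $L^{r+1}$ to $P\times Z$ is $\sum_{p+q=r}H_1^pH_2^q$. In each of the first two formulas, only the term with $p=k+1$ contributes, and $w\cdot H^{k+1}=c_j(\cN)\cdot H^{n-j}$.

On $T=\PP(\cT)$, we have $L=H$ and $A_1=A_2=A$, and $\zeta$ is the class of $\cO(1)$. Thus $\Xi$ pushes forward to
\[
\sum_{l=0}^kc_l(V\otimes\cO/\cT)\,H^{k-l}=c_k(\cQ).
\]
The last formula now follows from Proposition \ref{prop-gamma}.
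\end{proof}

\subsection{Proof of Theorem \ref{thm-proportional}}

\begin{prop}
\label{prop-delta}
We have $\delta\,H^m=1$.
\end{prop}

\begin{proof}
Set
\[
\alpha_b\coloneqq\langle L^{N+1-b}\zeta^bF_1\rangle,\qquad
\beta_b\coloneqq\langle L^{N+1-b}\zeta^bF_2\rangle,\qquad
\eta_b\coloneqq\langle L^{N+2-b}\zeta^b\rangle,
\]
all of which are zero for $b>N$. These numbers are nonnegative. By \eqref{eq-L}, we have $\eta_b=\sum_{t\ge b}(\alpha_t+\beta_t)$, and this holds already before taking the limit. Since $\eta_0=\delta H^m$, they are all finite. As $L=H_1$ on $F_1$, Lemma \ref{lem-formulas} gives
\[
\sum_b\alpha_b=\gamma(H)=1.
\]

For $0\le b\le N$, we apply Lemma \ref{lem-hodge} on $W$ with $\Omega=\Omega_0L^{N-b}\zeta^b$, taking for $B$ the pull-back of $t_0R$ to $F_1$. Let us check the assumption. By \eqref{eq-residual}, a local equation of $t_0R$ on $T$ is the restriction of a local section $h$ of $\mathfrak b$. No component of $F_2$ maps into $T$, so $\mathcal I_T$ generates the unit ideal at the generic point of each component. The first inclusion in \eqref{eq-residual} then gives $\dv(h)\ge F_2$ on $W$.

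The number $\epsilon$ of Lemma \ref{lem-hodge} satisfies
\[
0\le\lim\frac{\epsilon}{d^2}
\le t_0\langle R_1\Xi F_1\rangle
\underset{\text{(Lem. \ref{lem-formulas})}}{=}t_0\,\gamma(\bR)
\underset{\text{(Prop. \ref{prop-critical})}}{=}0.
\]
Divide the matrix of Lemma \ref{lem-hodge} by $d^2$ and pass to the limit. We obtain the matrix of Lemma \ref{lem-numerical}, and it still has at most one positive eigenvalue. Since $(\alpha_b)$ is nonzero, all $\beta_b$ vanish. Hence $\delta H^m=\eta_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-proportional}]
The number $\delta$ does not depend on the maps $\varphi_i$. Proposition \ref{prop-delta} for constant maps gives $\delta\deg\bY=1$. For the given maps, it gives $\delta\deg\bY\cdot\deg(\bY'/\bY)=1$. So $\bY'\to\bY$ is birational.

It is enough to prove the formula when $A$ is nef. In this case $\langle A_2\Xi F_2\rangle\ge0$, so \eqref{eq-telescope} and Lemma \ref{lem-formulas} yield
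\begin{equation}
\label{eq-upper}
\gamma(A)\le\delta\,A\cdot H^{m-1}.
\end{equation}
Let $\pi$ be the morphism from $\bZ$ to the normalization of $\bY$. For large $t$, the linear system $|tH-\pi_*A|$ has no fixed component. After passing to a higher model, its strict transform is base point free, of class $A'$ say. Then $tH-A-A'$ is linearly equivalent to a combination of $\pi$-exceptional prime divisors. Each of these is a component of $\bR$, so $\gamma$ vanishes on it by Proposition \ref{prop-critical}. Each also has zero intersection with $H^{m-1}$. Therefore
\[
\gamma(A)+\gamma(A')=t=\delta\,A\cdot H^{m-1}+\delta\,A'\cdot H^{m-1}.
\]
Since \eqref{eq-upper} holds for both $A$ and $A'$, it is an equality.
\end{proof}

\section{Extension of rational maps and restriction of stable sheaves}
\label{sec-proof}

\subsection{Extension of rational maps}

We say that $\Phi\colon Y\dashrightarrow\PP^M$ \emph{extends} $\varphi\colon X\dashrightarrow\PP^M$ if $X\subset Y$, the map $\Phi$ is defined at the generic point of $X$, and $\Phi|_X=\varphi$.

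\begin{prop}
\label{prop-extension}
Assume Setup \ref{setup}. Then $\bY'$ is the closed graph of a rational map $\boldsymbol\Phi\colon\bY\dashrightarrow\PP^M_K$. For almost all $i$, the map $\Phi_i$ extends $\varphi_i$, and
\[
\mu(\Phi_i)=\mu(\boldsymbol\Phi)=\lim\mu(\varphi).
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm-proportional}, the morphism $\bY'\to\bY$ is an isomorphism over a dense open subset. Almost all $X_i$ meet the fiber of this subset, and $Y_i'$ contains the graph of $\varphi_i$. So $\Phi_i$ extends $\varphi_i$. For the slopes, apply Theorem \ref{thm-proportional} to the pull-back of $\cO_{\PP^M}(1)$.
\end{proof}

\begin{thm}
\label{thm-extension}
For all $N,M\in\N$ and $a,\varepsilon>0$, there is an integer $D$ with the following property. If $X\subset\PP^N$ is smooth with $2\dim X>N$, then every $\varphi\colon X\dashrightarrow\PP^M$ with $\mu(\varphi)\le a$ has an extension $\Phi\colon Y\dashrightarrow\PP^M$ with $\deg Y\le D$ and $|\mu(\Phi)-\mu(\varphi)|<\varepsilon$.
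\end{thm}

\begin{proof}
Otherwise, for each $i\ge1$, choose a pair $(X_i,\varphi_i)$ for which the conclusion fails with $D=i$. Then $X_i\ne\PP^N$, and almost all $X_i$ have the same dimension. So we are in Setup \ref{setup}. For almost all $i$, we have $\deg Y_i=\deg\bY\le i$, and Proposition \ref{prop-extension} gives an extension with $|\mu(\Phi_i)-\mu(\varphi_i)|<\varepsilon$. This is a contradiction.
\end{proof}

\subsection{Restriction of stable sheaves}

We first express stability in terms of rational maps. Let $\cE$ be a quotient of $\cO_{\PP^N}^{\oplus p}$, and let $Y$ be a subvariety of positive dimension. A torsion-free quotient $\mathcal F$ of $\cE_Y$ of rank $\rho$ is determined by its generic fiber, and hence by its Pl\"ucker map
\[
\varphi_{\mathcal F}\colon Y\dashrightarrow\PP^{\binom p\rho-1}.
\]
On the normalization of $Y$, the sheaf $\mathcal F$ is locally free in codimension one and generated by the $p$ given sections. Therefore
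\begin{equation}
\label{eq-plucker}
c_1(\mathcal F)\cdot H^{\dim Y-1}=\mu(\varphi_{\mathcal F})\deg Y.
\end{equation}

\begin{thm}
\label{thm-inherit}
For every bounded family of coherent sheaves on $\PP^N$, there is an integer $D$ with the following property. Let $\cE$ be a member of the family, and let $X\subset\PP^N$ be a smooth subvariety with $2\dim X>N$ such that $\cE_X$ is not stable. Then $X$ is contained in a subvariety $Y$ of degree at most $D$ such that $\cE_Y$ is not stable.
\end{thm}

\begin{proof}
After a common twist, all members of the family are $0$-regular. They then have presentations
\[
\cO(-1)^{\oplus q}\longrightarrow\cO^{\oplus p}\longrightarrow\cE\longrightarrow0
\]
with $p$ and $q$ bounded. Suppose that the conclusion fails for a pair $(\cE_i,X_i)$ with $D=i$, for each $i\ge1$. Then $X_i\neq\PP^N$. Again we omit the index. Let $r$ be the rank of $\cE_X$. By \eqref{eq-plucker}, there is a torsion-free quotient $\mathcal F$ of $\cE_X$, of rank $\rho$ with $0<\rho<r$, such that
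\begin{equation}
\label{eq-destab}
\frac{\mu(\varphi_{\mathcal F})}{\rho}\le\frac{\mu(\varphi_{\cE_X})}{r}.
\end{equation}
The integers $p$, $q$, $r$, $\rho$ and $\dim X$ are the same for almost all $i$. The presentation matrices define a sheaf $\mathbf E$ on $\PP^N_K$. Its generic rank on $\bY$ is $r$, because a minor vanishes on $\bY$ exactly when it vanishes on almost all $X_i$.

The map $\varphi_{\cE_X}$ is given by minors of size $p-r$ of the presentation matrix, so its slope is at most $p-r$. By \eqref{eq-destab}, the slope of $\varphi_{\mathcal F}$ is bounded as well. The variety $\bY$ depends only on the $X_i$. Hence Proposition \ref{prop-extension}, applied to the two sequences of maps, gives rational maps $\boldsymbol\Phi^\rho$ and $\boldsymbol\Phi^r$ on the same variety $\bY$ such that
\[
\frac{\mu(\boldsymbol\Phi^\rho)}{\rho}\le\frac{\mu(\boldsymbol\Phi^r)}{r}.
\]

For $e\in\{\rho,r\}$, the pairs consisting of a point $z$ and an $e$-dimensional quotient of the fiber $\mathbf E(z)$ form a closed subset of $\PP^N_K\times\PP_K^{\binom pe-1}$. Almost all of its fibers contain the graph of the corresponding Pl\"ucker map on $X_i$. So this subset contains the graph of $\boldsymbol\Phi^e$. Consequently, for almost all $i$, the map $\Phi^r$ is the Pl\"ucker map of $\cE_Y$, and $\Phi^\rho$ is that of a torsion-free quotient of $\cE_Y$ of rank $\rho$. By \eqref{eq-plucker}, the sheaf $\cE_Y$ is not stable. Since $X\subset Y$ and $\deg Y=\deg\bY\le i$ for almost all $i$, we have a contradiction.
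\end{proof}

\begin{cor}
\label{cor-restriction}
Let $\cE$ be a stable torsion-free sheaf on $\PP^N$. There is an integer $s$ such that $\cE_X$ is stable for every smooth subvariety $X$ with $2\dim X>N$ which lies on no hypersurface of degree at most $s$. If $\cE$ is reflexive, then $s$ depends only on $N$, $\rk\cE$, $c_1(\cE)$ and $c_2(\cE)$.
\end{cor}

\begin{proof}
Take $s=D$ in Theorem \ref{thm-inherit}. If $\cE_X$ is not stable, then the subvariety $Y$ given there is different from $\PP^N$. So it lies on a hypersurface of degree at most $\deg Y\le s$. The last assertion holds because stable reflexive sheaves with fixed rank, $c_1$ and $c_2$ form a bounded family \cite[Theorem 4.4]{Lan04}.
\end{proof}

\subsection{Outlook}
\label{subsec-outlook}

Lemmas \ref{lem-chern}, \ref{lem-algebraic} and \ref{lem-limit} remain valid when $2n=N$. In that case, however, \eqref{eq-self} is an equality of numbers. It cannot be intersected with a divisor, as we did in Propositions \ref{prop-gamma} and \ref{prop-critical}. For plane curves, Theorem \ref{thm-main} for vector bundles is Bogomolov's theorem. We do not know whether it holds for $n$-folds in $\PP^{2n}$ with $n\ge2$.

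It would also be useful to have an explicit value of $s$. For divisors, the bound in \cite{Lan04} is linear in the discriminant of $\cE$, and one may ask whether the same is true in Corollary \ref{cor-restriction}.

\section{Counterexamples}
\label{sec-examples}

\begin{ex}
\label{ex-counter}
Let $n\ge1$ and $N>2n$, and set $c\coloneqq N-n$, so that $2c>N$. Let
\[
\widetilde\PP\coloneqq\{z_0y_1=z_1y_0\}\subset\PP^N\times\PP^1
\]
be the blow-up of $\Lambda\coloneqq\{z_0=z_1=0\}$, and let $A$ be the pull-back of $\cO_{\PP^1}(1)$. For $e\ge1$, let $X\subset\widetilde\PP$ be the intersection of $c$ general members of the very ample system $|e(H+2A)|$. It is smooth and irreducible, of dimension $n$.

We first show that $X\to\PP^N$ is a closed embedding. The subschemes of length two in the fibers of $\widetilde\PP\to\PP^N$ form a family of dimension $\dim\Lambda+2=N$. Each of them imposes $2c>N$ independent conditions on the equations of $X$. So $X$ contains none of them, as required.

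Next, fix $s$, and choose a finite set $S\subset\PP^N\setminus\Lambda$ which lies on no hypersurface of degree $s$. If $e\ge|S|$, the members of $|e(H+2A)|$ through $S$ have no other base point. So some complete intersection of $c$ members has dimension $n$ and contains $S$. It lies on no hypersurface of degree $s$, and this is an open condition in a flat family. Hence the general $X$ lies on no hypersurface of degree at most $s$.

Finally, we compute slopes. The linear form $y_1z_0-y_0z_1$ defines a line subbundle of $V^\vee\otimes\cO_{\widetilde\PP}$ which maps to zero in $\cO(H)$. By the Euler sequence,
\[
\cO_X(-A)\subset\Omega^1_{\PP^N}(1)|_X.
\]
On $\widetilde\PP$ we have $H^N=A\cdot H^{N-1}=1$ and $A^2=0$. Thus $\deg X=(2c+1)e^c$ and $A\cdot H^{n-1}\cdot X=e^c$. After dividing by $\deg X$, the slopes of the two bundles satisfy
\[
-\frac1{2c+1}>-\frac1N.
\]
Therefore $T_{\PP^N}|_X$ is not semistable, although $T_{\PP^N}$ is stable. This proves Theorem \ref{thm-main-counter}.

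The same example shows that Theorem \ref{thm-main-extension} fails when $2n<N$. The projection $X\to\PP^1$ has slope $1/(2c+1)$, whereas every nonconstant rational map on $\PP^N$ has slope at least one.
\end{ex}

\end{document}
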